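\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{MT}{Main Theorem}
\newtheorem*{CMT}{Corollary to Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Isom}{Isom}
\title{Short Closed Geodesics on Manifolds with Ricci Curvature Bounded Below\footnote{2020 Mathematics Subject Classification. Primary 53C22; Secondary 53C23.}
\footnote{Keywords: closed geodesic, Ricci curvature, diameter, collapsing}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed Riemannian $n$-manifold of non-negative Ricci curvature. We first prove that $M$ has a closed geodesic of length at most $C(n)\diam M$. We then prove that any two points of $M$ are joined by $k$ geodesics of length at most $C(n)\,k\diam M$, for every $k$. Both results hold under an arbitrary lower bound for $\Ric\cdot\diam^2$, with constants depending on that bound. No lower bound for the volume is assumed.
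\end{abstract}

\section{Introduction}

Critical point theory on path spaces shows that every closed Riemannian manifold $M$ has a non-constant closed geodesic (Lyusternik--Fet), and that any two of its points are joined by infinitely many geodesics (Serre). It does not say how long these geodesics are.

Let $\ell(M)$ be the length of a shortest non-constant closed geodesic. Gromov \cite{G2} asked for a bound on $\ell(M)$ in terms of the volume, and a companion problem asks for a bound in terms of the diameter. If $M$ is not simply connected, then $\ell(M)\le2\diam M$. Croke \cite{Cr} obtained both kinds of bound for the $2$-sphere. In arbitrary dimension, the results closest to ours are the following two.

\begin{theorem}[Nabutovsky--Rotman \cite{NR1}]\label{old1}
If a closed $n$-manifold $M$ has sectional curvature at least $-1$, diameter at most $D$ and volume at least $v>0$, then $\ell(M)\le C(n,D,v)$.
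\end{theorem}

\begin{theorem}[Rotman \cite{Ro}]\label{old2}
If a closed $n$-manifold $M$ has $\Ric\ge n-1$, then $\ell(M)\le8\pi n$.
\end{theorem}

Rademacher \cite{Ra} improved the last constant. Wu and Zhu \cite{WZ} proved an analogue of Theorem \ref{old1} in dimension four, under a two-sided Ricci bound and again with a lower volume bound. As for Serre's theorem, Nabutovsky and Rotman \cite{NR2} found $k$ geodesics of length at most $4nk^2\diam M$ on every closed manifold. A bound linear in $k$ was obtained in \cite{BCRS} for simply connected manifolds satisfying the hypotheses of Theorem \ref{old1}.

We bound $\ell(M)$ by the diameter under a lower Ricci bound alone. To our knowledge, this problem was open even for non-negative sectional curvature and for Ricci-flat metrics.

\begin{MT}
For $n\ge2$ and $\kappa\ge0$ there is $C=C(n,\kappa)$ with the following property. Let $M$ be a closed connected Riemannian $n$-manifold of diameter $D$ with $\Ric\ge-(n-1)\kappa^2D^{-2}$. Then:
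\begin{enumerate}[{\rm ({A--}1)}]
\item $\ell(M)\le CD$.
\item If $M$ is simply connected, every continuous family of paths parametrized by a finite $m$-dimensional simplicial complex is homotopic, with the ends of each path fixed, to a family of paths of length at most $C(m+1)D$.
\item For every $k\ge1$, any two points of $M$ are joined by at least $k$ distinct geodesics $[0,1]\to M$ of length at most $CkD$.
\end{enumerate}
\end{MT}

Assertion (A--2) is a uniform version of a theorem of Gromov \cite{G1}, whose constant depends on the metric. The round sphere shows that the linear growth in (A--2) and (A--3) is optimal. Compared with Theorem \ref{old1}, there are two gains:
\begin{enumerate}[(1)]
\item Sectional curvature is replaced by Ricci curvature.
\item The manifold may be arbitrarily collapsed.
\end{enumerate}
On the other hand, our constant comes from a compactness argument and is not explicit. We make no claim about Gromov's volume question.

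\begin{CMT}
Every closed connected Riemannian $n$-manifold with $\Ric\ge0$ and $n\ge2$ satisfies $\ell(M)\le C(n)\diam M$.
\end{CMT}

By Myers' theorem, this contains Theorem \ref{old2} up to the value of the constant.

Our plan loosely resembles that of Kondo and Tanaka \cite{KT}. They use volume comparison along the minimal geodesics from one point to show that rays are plentiful, and they play this against the existence of a critical point. We work with the length functional. Volume comparison gives a net of geodesics in a local covering space, and the net is used to exclude deep local minima of the length.

Toponogov's theorem, the other tool of \cite{KT}, is not available here. We use instead the absence of small groups of isometries in limit spaces, as in the work of Fukaya--Yamaguchi and of Kapovitch--Wilking \cite{KW} on fundamental groups. Our local covering spaces are a continuous form of Stallings' folding. The principle that a bound on the depth of local minima controls families of paths is due to Nabutovsky and Rotman \cite{NR2}.

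Section \ref{simply} is not needed for (A--1). From now on we rescale so that
\begin{equation}\label{norm}
\diam M=1,\qquad \Ric\ge-(n-1)\kappa^2 .
\end{equation}

\section{Nets of Geodesics and Volume Growth}

In this section we construct the local covering spaces. The key result is Lemma \ref{key}, which realizes their identifications by homotopies of controlled length.

Paths are continuous and rectifiable. We write $|\sigma|$ for length, $\sigma\tau$ for concatenation and $\sigma^{-1}$ for reversal. The notation $\sigma\sim_L\tau$ means that $\sigma$ and $\tau$ are homotopic, with fixed ends, through paths of length at most $L$. This relation is transitive \emph{with the same $L$}, and it implies $\alpha\sigma\beta\sim_{L+|\alpha|+|\beta|}\alpha\tau\beta$. Reparametrizing a path or cancelling a backtrack needs no extra length.

Let $\iota$ be the injectivity radius of $M$, and let $[x,y]$ be the minimal geodesic between points at distance less than $\iota$. A path shorter than $\iota$ can be \emph{straightened} to the geodesic between its ends without increasing its length. If $d(\sigma(s),\tau(s))\le\delta<\iota$ for all $s\in[0,1]$, put $e_s=[\sigma(s),\tau(s)]$. The paths $\sigma|_{[0,s]}\,e_s\,\tau|_{[s,1]}\,e_1^{-1}$ show that
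\begin{equation}\label{slide}
\sigma\sim_{|\sigma|+|\tau|+2\delta}e_0\tau e_1^{-1}.
\end{equation}
Both homotopies depend continuously on the paths.

Let $P_r(p)$ be the set of paths from $p$ of length less than $r$. Call an equivalence relation $\equiv$ on $P_r(p)$ \emph{admissible} if equivalent paths have the same end and the following hold:
\begin{enumerate}[(i)]
\item If $\sigma\sim_L\tau$ for some $L<r$, then $\sigma\equiv\tau$.
\item If $\sigma a,\tau a\in P_r(p)$, then $\sigma\equiv\tau$ if and only if $\sigma a\equiv\tau a$.
\end{enumerate}
Having the same end is admissible, and so is any intersection of admissible relations. Let $X_r(p)$ be the quotient of $P_r(p)$ by the smallest admissible relation, and let $o$ be the class of the constant path.

\begin{lemma}\label{cover}
$X_r(p)$ is a connected Hausdorff Riemannian manifold, and the end-point map to $M$ is a local isometry. Moreover:
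\begin{enumerate}[{\rm (1)}]
\item Each $\sigma\in P_r(p)$ lifts to a path from $o$ to $[\sigma]$. Closed balls about $o$ of radius less than $r$ are compact.
\item If $\alpha$ runs from $p$ to $q$ and $r'\ge r+|\alpha|$, then $[\sigma]\mapsto[\alpha\sigma]$ defines a local isometry $T_\alpha:X_r(q)\to X_{r'}(p)$ over $M$. In particular, $T_\alpha$ is $1$-Lipschitz and carries lifts to lifts.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma$ ending at $x$, consider the section $y\mapsto[\sigma\,[x,y]]$ over a small ball about $x$. If two such sections agree at $y$, then they agree near $y$, by (i), (ii) and straightening. Hence they form an atlas, and we pull back the metric. Distinct classes over $x$ have disjoint sections by (ii), so the space is Hausdorff and lifts are unique.

By straightening, $t\mapsto[\sigma|_{[0,t]}]$ is continuous, so it is the lift of $\sigma$. In particular $\exp_o$ is defined on the open $r$-ball. The proof of the Hopf--Rinow theorem now joins $o$ to every point by a minimal geodesic, and (1) follows. For (2), the relation $[\alpha\sigma]=[\alpha\tau]$ on $P_r(q)$ is admissible, so it contains the smallest one.
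\end{proof}

We write $x\cdot\sigma$ for the end of the lift of $\sigma$ from $x$, whenever this lift exists. By (i), $x\cdot\sigma=x\cdot\tau$ if $\sigma\sim_L\tau$ and $d(o,x)+L<r$.

\begin{lemma}\label{net}
If $r\le R$ and $0<\delta\le1/4$, then the closed $r/4$-ball about $o$ in $X_r(p)$ has a $\delta r$-dense subset of at most $N(n,\kappa,R,\delta)$ points.
\end{lemma}

\begin{proof}
Take a maximal $\delta r$-separated subset. For each of its points $x$, the ball $B_{5r/8}(x)$ has compact closure and contains the disjoint $\delta r/2$-balls about all points of the subset. Apply the Bishop--Gromov comparison at the point whose small ball has least volume.
\end{proof}

\begin{lemma}\label{key}
For each $R$ there is $L=L(n,\kappa,R)$ such that $\sigma\sim_L\tau$ whenever $\sigma,\tau\in P_R(p)$ define the same point of $X_R(p)$.
\end{lemma}

\begin{proof}
Let $\mathrm A(r,S)$ be the statement that, for every base point, paths in $P_r$ defining the same point of $X_r$ are related by $\sim_S$. Straightening gives $\mathrm A(r,r)$ for $r<\iota$. We prove that
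\begin{equation}\label{step}
\mathrm A(r,S)\ \Longrightarrow\ \mathrm A(2r,S+C_0r)\qquad(r\le R),
\end{equation}
where $C_0=C_0(n,\kappa,R)$. Summing over the scales $r=2^{-j}R$ then proves the lemma. To prove (\ref{step}), rescale so that $r=1$ and fix $p$. Call a path \emph{moderate} if it starts within distance $4$ of $p$ and has length at most $20$.

\medskip\noindent\emph{Step 1: a finite net of paths.}
Choose a $1/8$-net of bounded cardinality in the closed $4$-ball about $p$. For each $q\in M$, Lemma \ref{net} and $\mathrm A(1,S)$ give a set $F_q$ of boundedly many geodesics from $q$, of length at most $1/4$, with the following property. Every path from $q$ of length at most $1/4$ is related by $\sim_S$ to some $f\beta$, where $f\in F_q$ and $|\beta|\le1/8$.

Cut a moderate path $\sigma$ into arcs $\sigma_1,\dots,\sigma_{160}$ of length at most $1/8$. Join its initial point to the net by a path $\alpha$ with $|\alpha|\le1/8$, and put $\beta_0=\alpha^{-1}$. In $\alpha\beta_0\sigma$, replace $\beta_{j-1}\sigma_j$ by $f_j\beta_j$ for $j=1,\dots,160$ in turn. This gives
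\begin{equation}\label{netform}
\sigma\sim_{S+70}\alpha f\beta,\qquad|\alpha|,|\beta|\le1/8,\qquad f=f_1\cdots f_{160}.
\end{equation}
Here $|f|\le40$, and $f$ belongs to a set $F$, independent of $\sigma$, whose cardinality is bounded in terms of $n,\kappa,R$.

\medskip\noindent\emph{Step 2: a range in which extra length does not help.}
For $f\in F$, the number $\lambda_L(f)=\inf\{|f'|:f'\sim_Lf\}$ lies in $[0,40]$ and is non-increasing in $L$. By the pigeonhole principle there is $L\in[S+70,S+C_1(n,\kappa,R)]$ such that
\[
\lambda_{L-1}(f)<\lambda_{L+31}(f)+1/4\qquad\text{for all }f\in F.
\]
We claim that, for moderate $\sigma$,
\begin{equation}\label{stable}
\sigma\sim_{L+30}\tau\ \Longrightarrow\ \sigma\sim_L\tau'\ \text{ for some $\tau'$ with }|\tau'|<|\tau|+1 .
\end{equation}
Indeed, (\ref{netform}) gives $f\sim_{L+31}\alpha^{-1}\tau\beta^{-1}$. Hence $f\sim_{L-1}f'$ with $|f'|<|\tau|+1/2$, and we take $\tau'=\alpha f'\beta$.

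\medskip\noindent\emph{Step 3: an admissible relation.}
A \emph{state} is a path from $p$ of length at most $4$. For states $x,y$, write $xEy$ if there are states $u,v$ and a path $c$ such that
\[
|c|\le9,\qquad u\sim_{L+10}v,\qquad x\sim_Luc,\qquad y\sim_Lvc .
\]
Let $\approx$ be the equivalence relation generated by $E$. For states we have
\begin{equation}\label{sandwich}
x\sim_{L+10}y\ \Longrightarrow\ xEy,\qquad\quad x\approx y\ \Longrightarrow\ x\sim_{L+19}y .
\end{equation}
Suppose that $x\approx y$, $|a|<2$, $xa\sim_Lz$ and $ya\sim_Lz'$, where $|z|,|z'|<2$. We show that $z\approx z'$.

Take $x=x_0Ex_1E\cdots Ex_m=y$ with $m\ge1$. Since $x_ja\sim_{L+21}z$, (\ref{stable}) provides states $z_j\sim_Lx_ja$. We may take $z_0=z$ and $z_m=z'$. Let $u,v,c$ witness $x_jEx_{j+1}$. Then $uca\sim_{L+2}z_j$ and $vca\sim_{L+2}z_{j+1}$. Thus $ca\sim_{L+6}u^{-1}z_j$, and the last path has length at most $8$. By (\ref{stable}), $ca\sim_Lc'$ with $|c'|\le9$. Therefore
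\[
uc'\sim_{L+4}z_j,\qquad vc'\sim_{L+4}z_{j+1}.
\]
Both $uc'$ and $vc'$ are moderate and related to $z$ by $\sim_{L+21}$. By (\ref{stable}) again, there are states $w\sim_Luc'$ and $w'\sim_Lvc'$. Now $wEw'$ by definition, while $z_jEw$ and $w'Ez_{j+1}$ by (\ref{sandwich}). Hence $z\approx z'$.

Applying this with $a$ and with $a^{-1}$ gives both directions of (ii) for the restriction of $\approx$ to $P_2(p)$. Condition (i) follows from (\ref{sandwich}). So this restriction is admissible, and (\ref{sandwich}) yields $\mathrm A(2,S+C_1+19)$.
\end{proof}

\section{Iterated Loops and the Limit Space}\label{limit}

Here we pass to a limit of the spaces $X_R$. Our aim is Lemma \ref{null}, which gives a property of loops that survives any number of conjugations.

Throughout this section and the next, $(M_i,p_i)$ is a sequence of pointed closed $n$-manifolds satisfying (\ref{norm}). Limits and the words ``almost all $i$'' refer to a fixed non-principal ultrafilter. We often use the following principle: if a statement holds for almost all $i$ along every sequence of choices, then for almost all $i$ it holds for all choices. We abbreviate $X_R(p_i)$ to $X_R$ and write $d_R$ for its distance.

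Consider sequences $\sigma=(\sigma_i)$ of paths from $p_i$ of bounded length. Identify $\sigma$ and $\tau$ if $\sigma_i\sim_L\tau_i$ for some $L$ and almost all $i$. By Lemma \ref{key}, this happens exactly when, for some $R$, they define the same point of $X_R$ for almost all $i$. The classes of loops form a group $\Gamma$. Cutting loops into arcs of length at most $1$ shows that $\Gamma$ is generated by loops of length at most $3$.

By Lemma \ref{cover}(2), $d_R$ is non-increasing in $R$. Put
\[
d(\sigma,\tau)=\lim_{R\to\infty}\lim_i d_R([\sigma_i],[\tau_i]),
\]
and let $(Y,o)$ be the metric space defined by this pseudometric. By the same lemma, $\Gamma$ acts on $Y$ by $1$-Lipschitz maps, hence by isometries.

\begin{lemma}\label{Y}
The closed $b$-ball about $o$ in $Y$ is compact and consists of the points represented by paths of length at most $b$. For $b,\eta>0$ there is $R=R(b,\eta)>4b$ such that all such paths satisfy
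\begin{equation}\label{dini}
d(\sigma,\tau)\le\lim_i d_R([\sigma_i],[\tau_i])\le d(\sigma,\tau)+\eta .
\end{equation}
Moreover, $\Isom(Y)$ is a Lie group.
\end{lemma}

\begin{proof}
By Lemma \ref{net}, the ultralimit of the closed $b$-balls in $X_{4b}$ is compact. On it, the continuous pseudometrics $\lim_id_R$ decrease to the continuous pseudometric $d$. Dini's theorem gives (\ref{dini}). The image of this ultralimit in $Y$ is compact. It is dense in the closed $b$-ball, as one sees by truncating minimal geodesics of $X_R$. This proves the first assertion.

By a diagonal choice, $Y$ is a pointed Gromov--Hausdorff limit of $n$-manifolds with $\Ric\ge-(n-1)\kappa^2$ in which closed balls of radii tending to infinity are compact. For limits of complete manifolds, the last assertion is the theorem of Colding and Naber \cite{CN}. We use its extension \cite{GS,So}: \emph{the isometry group of an $\mathrm{RCD}^*(K,N)$ space with $N<\infty$ is a Lie group}.

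To apply it, we use a standard time change (cf.\ \cite{St}). Sum the cut-off functions of \cite[Theorem 6.33]{CC} over a unit net, and compose with a fixed function. This gives a compactly supported $\phi$ with values in $[0,1]$, equal to $1$ on a ball of radius tending to infinity, with $|\nabla\phi|+|\Delta\phi|\le C(n,\kappa)$. Put $w=-\log\phi$ on the component of $\{\phi>0\}$ containing the base point. The metric $e^{2w}g$ is complete. With the measure $e^{2w}d\mathrm{vol}_g$, its $(n+1)$-dimensional Bakry--\'Emery tensor is
\[
\Ric-(\Delta w)g-(n-1)(n-2)\,dw\otimes dw\ \ge\ -C'(n,\kappa)\,e^{2w}g .
\]
These weighted manifolds are $\mathrm{RCD}^*(-C',n+1)$ spaces, and they still converge to $Y$. By stability, $Y$ with a normalized limit measure is such a space too.
\end{proof}

A Lie group has no small subgroups. So we can fix $\rho\ge1$ and $0<\varepsilon<1/4$ such that $\|\gamma\|:=\max\{d(\gamma y,y):d(o,y)\le\rho\}$ satisfies
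\begin{equation}\label{nss}
\gamma\in\Isom(Y),\quad\|\gamma^k\|\le\varepsilon\text{ for all }k\ge1\quad\Longrightarrow\quad\gamma=\mathrm{id}.
\end{equation}
The function $\|\cdot\|$ is continuous, symmetric and subadditive, and its sublevel sets are compact.

We also need paths of unbounded length. Call a sequence $w=(w_i)$ of paths from $p_i$ \emph{tame} if, for some $b<R$ and almost all $i$, the path $w_i$ lifts from $o$ into the closed $b$-ball of $X_R$. The ends of the lifts define a point of $Y$. If the $w_i$ are loops, they also define an element $[w]\in\Gamma$. Neither depends on $R$.

\begin{lemma}\label{tame}
\begin{enumerate}[{\rm (1)}]
\item If $v$ is a tame sequence of loops and $w$ is tame, then $vw$ is tame. Its end is the image of the end of $w$ under $[v]$. For loops, $[vw]=[v][w]$.
\item Let $w$ be tame, and suppose that every sequence of initial arcs of $w$ ends within distance $b-1$ of $o$ in $Y$. If $\eta<1$, then almost all $w_i$ lift into the $b$-ball of $X_{R(b,\eta)}$.
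\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose $b<R$ serving both $v$ and $w$, and loops $h_i$ with $|h_i|\le b$ and $[h_i]=o\cdot v_i$. In $X_{R+b}$, follow the lift of $v_i$ by the image under $T_{h_i}$ of the lift of $w_i$.

If (2) failed, we could stop the lifts when they first reach distance $b$ from $o$. By (\ref{dini}), these initial arcs would end at distance at least $b-\eta$ from $o$ in $Y$.
\end{proof}

Call a sequence $g$ of loops of bounded length \emph{null} if, for every sequence of integers $j_i\ge0$, the sequence $(g_i^{j_i})$ is tame and acts trivially on $Y$. Call a single loop $g_i$ at $p_i$ \emph{$R$-small} if, for all $j\ge0$ and all paths $\sigma$ from $p_i$ with $|\sigma|\le\rho$, the path $g_i^j\sigma$ lifts to $X_R$ and
\[
d_R(o\cdot g_i^j\sigma,\ o\cdot\sigma)\le\varepsilon .
\]

\begin{lemma}\label{null}
\begin{enumerate}[{\rm (1)}]
\item Being null depends only on the conjugacy class in $\Gamma$.
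\item For each $b$ there is $R_b$ such that a sequence $g$ of loops of length at most $b$ is null if and only if almost all $g_i$ are $R_b$-small.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (2), taking $R_b=R(b+\rho+2,\varepsilon/2)$. Let $g$ be null. For any choices of $j_i$ and $\sigma_i$, Lemma \ref{tame} shows that $g_i^{j_i}\sigma_i$ lifts to $X_{R_b}$ and defines the same point of $Y$ as $\sigma$. By (\ref{dini}), almost all $g_i$ are $R_b$-small.

Conversely, if they are, then $w=(g_i^{j_i})$ is tame, and $\|[w]^k\|=\|[w^k]\|\le\varepsilon$ for every $k$. By (\ref{nss}), $[w]$ acts trivially.

For (1), let $g$ be null and $g_i'\sim_La_ig_ia_i^{-1}$, with $|a_i|$ bounded. By (2) and Lemma \ref{cover}(2), for large $R$ all the paths $a_ig_i^ja_i^{-1}$ lift into a ball of $X_R$ whose radius is independent of $j$ and $R$. Take $R$ larger than this radius plus $L$. By induction on $j$, the path $(g_i')^j$ lifts and has the same end as $a_ig_i^ja_i^{-1}$. Hence $((g_i')^{j_i})$ is tame, and its class is $a[(g_i^{j_i})]a^{-1}$, which acts trivially.
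\end{proof}

\begin{theorem}\label{free}
Suppose that, in each $M_i$, every loop of length at most $3$ is freely contractible through loops of length at most $3$. Then $\Gamma$ acts trivially on $Y$.
\end{theorem}

\begin{proof}
By Lemma \ref{null}, the following holds for almost all $i$ and all loops $g,g',a$ at $p_i$ of length at most $5$:
\begin{equation}\label{conj}
g\text{ is $R_5$-small and }g'\sim_{12}aga^{-1}\ \Longrightarrow\ g'\text{ is $R_5$-small}.
\end{equation}
Fix such an $i$ and a loop $\gamma$ at $p_i$ with $|\gamma|\le3$. From a free contraction, select loops $\gamma_0,\dots,\gamma_m=\gamma$ such that $\gamma_0$ is constant and consecutive loops are pointwise closer than $\min\{\iota,1/4\}$. Let $\mu_j$ be a minimal geodesic from $p_i$ to $\gamma_j(0)$, and put
\[
g_j=\mu_j\gamma_j\mu_j^{-1},\qquad a_j=\mu_{j+1}\,[\gamma_{j+1}(0),\gamma_j(0)]\,\mu_j^{-1}.
\]
Then $g_0\sim_2\mathrm{const}$, and $g_{j+1}\sim_{12}a_jg_ja_j^{-1}$ by (\ref{slide}). The constant loop is $R_5$-small. By (\ref{conj}) so is $g_m=\gamma$, however large $m$ may be. Thus the generators of $\Gamma$ are null.
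\end{proof}

\section{Null Loops and Simple Connectivity}\label{simply}

This section proves the conclusion of Theorem \ref{free} under a purely topological hypothesis.

\begin{theorem}\label{sc}
If the $M_i$ are simply connected, then $\Gamma$ acts trivially on $Y$.
\end{theorem}

We divide out the null elements and apply the structure theory of approximate groups \cite{BGT}. That theory was applied to limits of simply connected spaces by Zamora \cite{Z}. The first lemma adapts Gleason's convolution argument, in the form used in \cite{BGT}.

\begin{lemma}\label{gleason}
The null elements form a normal subgroup of $\Gamma$.
\end{lemma}

\begin{proof}
Let $g,h$ be null, of length at most $b_0$. The points $o\cdot g_i^j$ lie in a finite set, and lifting is injective, so they repeat periodically. Hence $g^{-1}$ is null, and so is $h^{-1}$. By Lemma \ref{null}(1), it remains to show that every sequence of words in $g_i^{\pm1},h_i^{\pm1}$ is tame and acts trivially.

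Put $t=\varepsilon/10$. By compactness and (\ref{nss}), there is $k_0$ such that $t/2\le\|\gamma\|\le t$ implies $\|\gamma^k\|>\varepsilon$ for some $k\le k_0$. There are also $e_1,\dots,e_K\in\Gamma$, of length at most $1$, such that each $y\in\Gamma$ with $\|y\|\le t$ has $\|ye_l\|\le t/4$ for some $l$. Put $\eta=t/(100Kk_0)$, and work in $X_R$ with $R=R(b_0+\rho+3k_0+10,\eta)$.

For $y\in X_R$ over $p_i$, let $\|y\|_i=\sup_{|\sigma|\le\rho}d_R(y\cdot\sigma,o\cdot\sigma)$, with value $\infty$ if a lift fails to exist. For the sequences used below, (\ref{dini}) gives
\begin{equation}\label{norms}
\|y\|\le\lim_i\|y_i\|_i\le\|y\|+\eta .
\end{equation}
If, for almost all $i$, all words $w$ lift with $\|o\cdot w\|_i\le t$, then (\ref{nss}) finishes the proof.

Otherwise let $w_i$ be a shortest word for which this fails, and let $m=m_i$ be its number of letters. Since letters act trivially, every sequence of words with at most $m$ letters is tame and has norm at most $t$. In particular $t-\eta\le\|[w]\|\le t$. Choose $k\le k_0$ with $\|[w]^k\|>\varepsilon$. By Lemma \ref{tame}, all the lifts below exist in $X_R$ for almost all $i$.

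Let $B=\{y:\|y\|_i\le t\}$, a non-empty finite set. Let $\nu(z)$ be the least number of letters in a word whose lift leads from $B$ to $z$. Define
\[
\chi(y)=(t-\|y\|_i)_+,\qquad\psi(z)=(1-\nu(z)/m)_+,\qquad\Phi(x)=\sum_{y\in B}\chi(y)\,\psi(y\cdot x).
\]
For some $l$, the injection $y\mapsto y\cdot e_l$ sends at least $|B|/K$ points of $B$ into $\{\chi\ge t/2\}$. Sequences with $\psi>0$ have norm at most $2t$, whereas the sequences $y\cdot w^k$ with $y\in B$ have norm greater than $9t$. Thus
\begin{equation}\label{drop}
\Phi(\text{empty word})\ge\frac{t|B|}{2K},\qquad\Phi(w^k)=0 .
\end{equation}

Let $x$ be a prefix of $w^k$ and $q$ the next letter. Let $\chi_j$ be the push-forward of $\chi$ under the injection $y\mapsto y\cdot xq^j$. Then
\[
\Delta_j:=\Phi(xq^{j+1})-\Phi(xq^j)=\sum_z\chi_j(z)\bigl(\psi(z\cdot q)-\psi(z)\bigr),
\]
and $|\psi(z\cdot q)-\psi(z)|\le1/m$.

Let $z$ lie in the support of $\chi_0$ or of $\chi_j$. Because $q$ is null, the points $z\cdot x^{-1}$ and $z\cdot q^{-j}x^{-1}$ define the same isometry of $Y$, for any sequence of choices of $z,x,j$. By (\ref{norms}), for almost all $i$ we have $|\chi_j-\chi_0|\le2\eta$ for all $x$ and $j$. Hence $|\Delta_j-\Delta_0|\le4\eta|B|/m$.

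For fixed $i$ the function $\Phi$ is bounded, so the averages of the $\Delta_j$ tend to zero. Therefore $|\Delta_0|\le4\eta|B|/m$. Summing over the $km$ letters of $w^k$ and using (\ref{drop}), we get $t/(2K)\le4\eta k_0$. This contradicts the choice of $\eta$.
\end{proof}

Let $\Lambda$ be the quotient of $\Gamma$ by this subgroup. It acts on $Y$. Let $\Lambda(b)$ be the set of classes of loops of length at most $b$, and put $A=\Lambda(3)$. Then $A$ generates $\Lambda$. An element moving $o$ by less than $b$ lies in $\Lambda(b)$. Since $Y$ is proper, each $\Lambda(b)$ is therefore covered by finitely many left translates of $A$.

By Lemma \ref{null}(2), $g=h$ in $\Lambda(b)$ exactly when almost all $g_ih_i^{-1}$ are $R_{2b}$-small. So, for almost all $i$, this condition is an equivalence relation on loops of length at most $b$. It has finitely many classes, since loops with the same end in $X_{b+1}$ are equivalent. Thus $\Lambda(b)$ is an ultraproduct of finite sets $\Lambda_i(b)$. The equation $gh=k$ is detected for each $i$ in the same way, so almost all $\Lambda_i(b)$ are cancellative local groups. Write $A_i=\Lambda_i(3)$.

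A subset of $\Lambda$ is \emph{internal} if it is an ultraproduct of subsets of $\Lambda_i(b)$ for some $b$. It is \emph{$\sigma$-internal} if it is a countable union of internal sets. We use the usual \emph{saturation} property: a countable cover of an internal set by internal sets has a finite subcover.

A \emph{chain} is a sequence, indexed by $i$, of strings $1=x_0,\dots,x_m$ in $\Lambda_i(b)$, with $b$ fixed and $m=m_i$ arbitrary. Its \emph{steps} are the elements $x_{j-1}^{-1}x_j\in\Lambda$, for all choices $j=j_i$. They form an internal set. A normal subgroup is \emph{chain-closed} if it is $\sigma$-internal and contains the end of every chain whose steps it contains.

For the rest of this section, the $M_i$ are simply connected. Let $G$ be the closure of the image of $\Lambda$ in $\Isom(Y)$.

\begin{lemma}\label{quot}
\begin{enumerate}[{\rm (1)}]
\item $G$ is connected, and $\Lambda$ has no proper $\sigma$-internal subgroup of finite index.
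\item If $N$ is chain-closed and $\Lambda=BN$ for an internal set $B$, then $N=\Lambda$.
\item If $N$ is chain-closed and $\Lambda/N$ is abelian, then $N=\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi_i$ be the group with generators $A_i$ and, as relations, all words of at most four letters that are trivial in $\Lambda_i(12)$. We claim that $\Pi_i$ is trivial for almost all $i$.

Join $p_i$ to each point by a fixed minimal geodesic. This closes up each arc $\alpha$ of length at most $1$ to an element $\hat\alpha\in A_i$. Every generator is a product of three such elements. The relations allow us to subdivide these arcs, cancel backtracks and straighten short arcs, since these are homotopies of bounded length. A fine triangulation of a null-homotopy now shows that every generator is trivial.

(1) Suppose that a homomorphism of $\Lambda$ takes finitely many values on $A$, with $\sigma$-internal fibres. By saturation, the fibres in $A$ are internal. So the homomorphism induces homomorphisms of almost all $\Pi_i$, and is therefore trivial. This applies to the action on the cosets of a $\sigma$-internal subgroup of finite index.

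It also applies to $\Lambda\to G/G_0$, where $G_0$ is the identity component. Indeed, for small $\delta$, all elements of $G$ of norm at most $3\delta$ lie in $G_0$. By (\ref{dini}), some internal set lies between $\{\|\cdot\|<\delta\}$ and $\{\|\cdot\|\le3\delta\}$, and this set generates the preimage of $G_0$. Hence $G=G_0$.

(2) We may assume $A\subset B$. By saturation, there are binary operations $*$ on the sets $B_i$ such that $x*y\in xyN$ in the ultraproduct. Call the following pairs in $B_i$ \emph{basic}:
\[
\bigl((x*y)*z,\ x*(y*z)\bigr),\qquad(x*1,\ x),\qquad\bigl((((x*a)*b)*c)*e,\ x\bigr),
\]
where $a,b,c,e\in A_i$ and $abce=1$. Let $\approx$ be the equivalence relation generated by the pairs $(u,v)$ and $(u*y,v*y)$, with $(u,v)$ basic and $y\in B_i$. It is preserved by right multiplication, because
\[
(u*y)*z\approx u*(y*z)\approx v*(y*z)\approx(v*y)*z .
\]
Thus $\Pi_i$ acts on $B_i/{\approx}$. As $\Pi_i$ is trivial, $1\approx1*a$ for all $a\in A_i$. This gives a chain from $1$ to $1*a$ with steps in $N$. Hence $A\subset N$.

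(3) The quotient of $G$ by the closure of the image of $N$ is a connected abelian Lie group, hence the product of some $\R^d$ and a torus. Let $\theta:\Lambda\to\R^d$ be the resulting homomorphism, which has dense image. Choose $c_1,\dots,c_d\in\Lambda$ whose images form a basis. Write $c^v=c_1^{v^1}\cdots c_d^{v^d}$ for $v\in\mathbb Z^d$, and put $N'=\bigcup_vNc^{2v}$. This is a normal $\sigma$-internal subgroup. The closure of its image is cocompact in $G$, so $\Lambda=\Lambda(b)N'$ for some $b$.

We check that $N'$ is chain-closed. Let $(x_j)$ be a chain with steps in $N'$. By saturation, we can assign to each step a vector $v$ from a fixed finite set so that the step lies in $Nc^{2v}$. Let $v_j$ be the partial sums of these vectors, and fix a large $T$. Up to and including the first index with $|v_j|>T$, the elements $x_jc^{-2v_j}$ form a chain with steps in $N$. They therefore lie in $N$, and $\theta(x_j)=\theta(c^{2v_j})$. Since $\theta$ is bounded on the original chain, no such index exists when $T$ is large. So the end of the chain lies in $N'$.

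By (2), $N'=\Lambda$. If $d>0$, then $c_1\notin N'$. Hence $d=0$ and $N=N'=\Lambda$.
\end{proof}\begin{proof}[Proof of Theorem \ref{sc}]
Almost all $A_i$ are $K$-approximate groups in the local groups $\Lambda_i(600)$, for a fixed $K$. Breuillard, Green and Tao \cite[Theorem 2.10]{BGT} proved that, \emph{for a finite $K$-approximate group $A_i$ in a local group, $A_i^4$ contains a coset nilprogression $P_i$ whose rank and step, and the ratio $|A_i|/|P_i|$, are bounded in terms of $K$}.

For the ultraproduct $P$ of the $P_i$, this provides an internal subgroup $H\subset P$ normalized by $P$, elements $u_1,\dots,u_r$, and an integer $s$, with two properties:
\begin{itemize}
\item Every element of $P$ is the end of a chain with steps in $H\cup\{u_1^{\pm1},\dots,u_r^{\pm1}\}$.
\item All commutators of degree $s+1$ in the $u_j$ lie in $H$.
\end{itemize}

A maximal disjoint family of translates $aP$ with $a\in A$ is finite, so finitely many cosets of $\langle P\rangle$ cover $A$. The closure of the image of $\langle P\rangle$ is therefore open in $G$, and equals $G$. It follows that $\Lambda=A\langle P\rangle$. By Lemma \ref{quot}(1), $\Lambda=\langle P\rangle$. In particular $H$ is normal, and it is clearly chain-closed.

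Let $N$ be chain-closed. If $g$ commutes modulo $N$ with all steps of a chain $(x_j)$, then it commutes modulo $N$ with its end, because $(gx_jg^{-1}x_j^{-1})$ is a chain with steps in $N$. Define
\[
Z_0=H,\qquad Z_{k+1}=\{g\in\Lambda:[g,u_j]\in Z_k\text{ for }j=1,\dots,r\}.
\]
By induction, this observation shows that $Z_{k+1}/Z_k$ is the centre of $\Lambda/Z_k$ and that $Z_{k+1}$ is chain-closed. Commutators of degree $s+1-k$ in the $u_j$ lie in $Z_k$. So $Z_s$ contains the $u_j$, hence $P$, and $Z_s=\Lambda$.

Lemma \ref{quot}(3) now gives successively $\Lambda=Z_{s-1}=\dots=Z_0=H$. Finally, Lemma \ref{quot}(2) with $B=H$ and $N=\{1\}$ shows that $\Lambda$ is trivial.
\end{proof}

\section{Proofs of Length Theorems}

We now deduce the Main Theorem. Throughout this section, $M$ satisfies (\ref{norm}).

\begin{theorem}\label{depth}
There is $S=S(n,\kappa)$ such that, if $M$ is simply connected, every path $\sigma$ satisfies $\sigma\sim_{|\sigma|+S}\tau$ for some $\tau$ with $|\tau|\le2$.
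\end{theorem}

\begin{proof}
There is $R=R(n,\kappa)>3$ such that, for every $p$, every loop at $p$ of length at most $3$ ends within distance $1/4$ of $o$ in $X_R(p)$. Otherwise, counterexamples with $R=i$ would give $g\in\Gamma$ with $d(go,o)\ge1/4$, contrary to Theorem \ref{sc}.

Let $|\sigma|=3/2$, and let $\mu$ be a minimal geodesic with the same ends. By Lemma \ref{key}, $\sigma\mu^{-1}\sim_Lh$ with $|h|\le1/4$. Thus $\sigma\sim_{L+4}h\mu$ and $|h\mu|\le5/4$. For a general path, apply this repeatedly to the initial arc of length $3/2$. We may take $S=L+4$.
\end{proof}

For manifolds satisfying the hypothesis of Theorem \ref{free}, that theorem replaces Theorem \ref{sc} in this proof. Only this case is used for (A--1).

The next lemma gives (A--2), since a finite $m$-complex embeds in $\R^{2m+1}$. It is a form of the estimate in \cite{NR2}; we prove it with the shifted grids of dimension theory.

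\begin{lemma}\label{family}
Let $M$ be simply connected and $K\subset\R^m$ compact, with $m\ge1$. Every continuous family $f$ of paths parametrized by $K$ is homotopic, with fixed ends, to a family of paths of length at most $(2S+27)m$.
\end{lemma}

\begin{proof}
Deform $f$ into a family of broken geodesics of constant speed. This does not increase lengths, and the lengths now have a finite maximum $\lambda$. Cut each $f(z)$ into $N=4m$ arcs $f_1(z),\dots,f_N(z)$ of equal length.

For $j=1,\dots,N$, take the cubical grid of small mesh $\delta$, translated by $(j\delta/N)(1,\dots,1)$. Let $\theta_j:\R^m\to[0,1]$ be continuous, zero near the walls of this grid, and equal to $1$ at distance at least $\delta/(3N)$ from them. Each coordinate of a point is that close to a wall for at most one $j$. So at every point, $\theta_j<1$ for at most $m$ indices $j$.

For each cube $Q$ of the $j$-th grid meeting $K$, choose $z_Q\in K\cap Q$. For $z\in K\cap Q$, deform $f_j(z)$ into $e_0f_j(z_Q)e_1^{-1}$ by (\ref{slide}). Then shorten the middle arc by one fixed homotopy from Theorem \ref{depth}. For small $\delta$, the lengths stay below $2\lambda/N+S+1$, and the final length is at most $3$.

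Run this homotopy up to time $\theta_j(z)$, for all $j$ simultaneously. The result is a continuous family with lengths at most
\[
3N+m(2\lambda/N+S+1)=\lambda/2+(S+13)m .
\]
Finitely many repetitions prove the lemma.
\end{proof}

\begin{proof}[Proof of {\rm(A--1)}]
Put $L=(2S+27)n$ and suppose that $\ell(M)>L$. Birkhoff's curve shortening then deforms every compact family of free loops of length at most $L$ into constant loops, without increasing lengths (see \cite{Kl}). In particular, $M$ satisfies the hypothesis of Theorem \ref{free} and is simply connected.

Let $k$ be least with $\pi_k(M)\ne0$. By the Hurewicz theorem, $2\le k\le n$. Take an essential map $f:S^{k-1}\to\Omega_pM$. By Lemma \ref{family}, we may assume that its loops have length at most $L$. In the free loop space, $f$ is then homotopic to a map into the constant loops, and so is null-homotopic because $\pi_{k-1}(M)=0$.

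The evaluation fibration has a section, so the inclusion of $\Omega_pM$ in the free loop space is injective on homotopy groups. This is a contradiction.
\end{proof}

\begin{proof}[Proof of {\rm(A--3)}]
Let $p,q\in M$. Suppose first that $M$ is simply connected. We use Schwarz's argument \cite{Sc} (see also \cite{NR2}). The space of paths from $p$ to $q$ has a rational cohomology class $u$, of positive even degree at most $2n-2$, all of whose powers are non-zero. The minimax lengths $c_1\le c_2\le\cdots$ of $u,u^2,\dots$ are lengths of geodesics. If two of them coincide, there are infinitely many geodesics of that length. The class $u^k$ is non-zero on a cycle of dimension at most $(2n-2)k$, so (A--2) gives $c_k\le2nkC$.

If $\pi_1(M)$ is finite, the universal cover has diameter at most $C(n,\kappa)$ by the diameter ratio theorem of \cite{KW}. Apply the previous case to the cover and project.

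If $\pi_1(M)$ is infinite, take a unit-speed ray from a lift of $p$ in the universal cover. Its points at times $3,6,\dots,3k$ lie within distance $1$ of distinct lifts of $q$. Minimal geodesics to these lifts project to $k$ distinct geodesics of length at most $3k+1$.
\end{proof}

The Corollary is the case $\kappa=0$ of (A--1).

\end{document}
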